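\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\Ga}{\mathbb G_{\mathrm a}}
\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\trop}{trop}
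\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\pr}{pr}

\title[The structure of rigid analytic groups]{Raynaud uniformization and the structure of rigid analytic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $C$ be an algebraically closed complete non-archimedean field. We determine the structure of connected smooth rigid analytic groups over $C$, with no properness assumption. First, we prove that such a group has a canonical Raynaud uniformization if and only if its adjoint eigenvalues have absolute value one. This covers all commutative groups and all quasi-compact groups, in every characteristic, and gives a new proof of L\"utkebohmert's theorem on abeloid varieties over $C$. Next, in characteristic zero, we prove that every connected rigid analytic group is a quotient of the semidirect product of a linear algebraic group and a filtered union of groups with good reduction. As applications, we characterize semi-abeloid varieties and $p$-divisible rigid analytic groups among all connected commutative groups.
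\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $C$ be an algebraically closed field, complete for a non-trivial non-archimedean absolute value. In this paper, we study connected smooth rigid analytic groups over $C$. The familiar examples are built from linear algebraic groups, from generic fibers of smooth formal group schemes, and from quotients by discrete subgroups. We show that these constructions account for all groups in characteristic zero, and for all commutative or quasi-compact groups in any characteristic.

\subsection{Background and motivation}
A connected commutative complex Lie group, compact or not, is the quotient of its Lie algebra by a discrete subgroup. Over $C$ the exponential map sees at most a small ball, and a different description is needed. For abelian varieties it is due to Tate, Raynaud \cite{Ray71} and Bosch--L\"utkebohmert \cite{BL91}. L\"utkebohmert \cite{Lut95}, \cite[Theorem 7.6.4]{Lut16} extended it to abeloid varieties, that is, to connected smooth \emph{proper} groups: such a group is $E/Y$, where $Y$ is a lattice and $E$ is an extension of an abeloid variety with good reduction by a torus. Kaib--Werner \cite{KW26} have recently extended this to base fields of higher rank.

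Beyond the proper case, particular classes are understood. Bosch studied affinoid groups and groups with good reduction \cite{Bos70,Bos76}. Fargues \cite{Far19} classified the commutative groups over a $p$-adic field on which multiplication by $p$ is finite, surjective and topologically nilpotent, and Gerth \cite{Ger26} treated families of these. Nguyen-Dang--Shen--Zhao \cite{NSZ26} link the theories of L\"utkebohmert and Fargues through rigid analytic 1-motives, and use them to study the conjugate uniformization of abeloid varieties. Many natural groups belong to none of these classes, for instance the universal vector extension of an abeloid variety \cite{Mac24}, or the tube in an abelian scheme of a non-zero proper abelian subvariety of its special fiber. To our knowledge there has been no general structure theorem, even for commutative groups.

\subsection{Raynaud uniformization}
A rigid group has \emph{good reduction} if it is the generic fiber of a smooth formal group scheme over $\cO_C$ with connected special fiber. A \emph{formal subgroup} of $G$ is an open subgroup with good reduction. We call $G$ \emph{distal} if all eigenvalues of $\Ad(g)$ have absolute value $1$, for every $g\in G(C)$. Commutative groups and quasi-compact groups are distal. For a torus $T$, let $T^1\subset T$ be the subgroup where all characters have absolute value $1$.

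\begin{theorem}[Corollary \ref{cor:filtered}, Proposition \ref{prop:cochar} and Theorem \ref{thm:unif}]\label{thm:A}
Let $G$ be a connected smooth distal rigid group over $C$.
\begin{enumerate}
\item The formal subgroups of $G$ form a filtered family. Their union $B$ is an open normal subgroup.
\item The homomorphisms $\Gm\to G$ are central and form a free abelian group $N$ of rank at most $\dim G$. Put $T=N\otimes\Gm$. The tautological map $T\to G$ embeds $T^1$ in $B$.
\item Put $E=(B\times T)/T^1$. There is a diagram of short exact sequences
\[
\xymatrix@R=14pt{&Y\ar@{^(->}[d]\\ T\ar@{^(->}[r]&E\ar@{->>}[r]\ar@{->>}[d]&B/T^1\\ &G}
\]
which is functorial in $G$. Here $B/T^1$ is a filtered union of groups with good reduction, and $E\to G$ is a covering for the analytic topology. The group $Y$ is constant, central and torsion free, and tropicalization embeds $Y\otimes\R$ in $N_\R$.
\item The group $G$ is generated by a quasi-compact open subset if and only if $B$ has good reduction, and then $Y$ is discrete in $N_\R$. It is quasi-compact if and only if moreover $\rk Y=\rk N$.
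\end{enumerate}
\end{theorem}

The hypothesis cannot be weakened, since a group generated by a central torus and a union of quasi-compact subgroups is distal. Two features are absent in the proper case: the special fibers can have unipotent parts, and $Y$ need not be finitely generated (Example \ref{ex}).

\subsection{Arbitrary groups in characteristic zero}
What is not distal turns out to be algebraic.

\begin{theorem}[Theorem \ref{thm:general}]\label{thm:B}
Assume $\operatorname{char}C=0$, and let $G$ be any connected rigid group over $C$. There are a closed connected distal subgroup $M\subset G$, a connected linear algebraic group $P$, and a homomorphism $\varphi:P\to G$ with finite kernel and normal image, such that $P_0=\varphi^{-1}(M)$ is a connected algebraic subgroup and
\[G\cong(P\rtimes M)/P_0.\]
In particular:
\begin{enumerate}
\item $G$ is a quotient of $L\rtimes B$, where $L$ is a connected linear algebraic group and $B$ is a filtered union of groups with good reduction;
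\item $G$ is itself such a union if and only if every homomorphism $\Gm\to G$ is trivial.
\end{enumerate}
\end{theorem}

We do not treat non-distal groups in positive characteristic. For a group over a smaller field, our results describe its base change to $C$; we do not discuss descent to a finite extension.

\subsection{Commutative groups}
Recall that a semi-abeloid variety is an extension of an abeloid variety by a torus. Let $p$ be the characteristic exponent of the residue field.

\begin{corollary}[Section \ref{sec:comm}]\label{cor:C}
Let $G$ be a connected smooth commutative rigid group over $C$.
\begin{enumerate}
\item There is an integer $h\le2\dim G$ such that, for all $m$ prime to $p$, the map $[m]:G\to G$ is finite \'etale and surjective with kernel $(\Z/m)^h$. The $\Z[1/p]$-module $Y[1/p]$ is finitely generated.
\item $G$ is semi-abeloid if and only if it is partially proper and generated by a quasi-compact open subset. In that case $B/T^1$ is the generic fiber of a formal abelian scheme.
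\item Let $C$ have mixed characteristic. Then $G$ is a $p$-divisible rigid analytic group in the sense of Fargues if and only if $h=0$ and $[p]$ is finite and surjective.
\item Let $C=\mathbb C_p$. Write $G[p']$ for the prime-to-$p$ torsion and $G\langle p^\infty\rangle(C)=\{g:p^ig\to0\}$. There is an exact sequence
\[0\to G[p']\oplus G\langle p^\infty\rangle(C)\to G(C)\to (N\otimes\log|C^\times|)/(Y\otimes\Q)\to0 .\]
\end{enumerate}
\end{corollary}

For proper $G$, part (2) and Theorem \ref{thm:A} give L\"utkebohmert's theorem over $C$, which our proofs do not use. Part (4) extends Fontaine's decomposition, proved for abeloid varieties in \cite[Theorem 1.4]{NSZ26}.

\subsection{Method of proof}
The outline of the proof of Theorem \ref{thm:A} is that of \cite[Chapter 7]{Lut16}: one generates formal subgroups from smooth formal schemes mapping to $G$, and one extends formal tori along annuli. Each step needs a new argument without properness.

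For the first step we multiply generic points, as in \cite[\S5.2]{Ber90}, and show that their powers stabilize. In the commutative case we adapt the bounded weight argument of Hrushovski--Rideau-Kikuchi \cite{HR19}. They proved a model-theoretic counterpart of Theorem \ref{thm:A}: an interpretable abelian group in an algebraically closed valued field maps to a group definable in the value group, and the kernel is a limit of stably dominated groups. For non-commutative groups we combine this argument with a stabilization lemma for linear representations.

For the second step we cover a quasi-compact subset of $G$ by semi-stable formal schemes, using Temkin's theorem \cite{Tem17}. A maximum principle shows that a single formal subgroup controls all the strata of such a cover. This replaces the compactification of curve fibrations in \cite{Lut16}.

Theorem \ref{thm:B} is reduced to Theorem \ref{thm:A} by means of contraction subgroups, a device familiar from Prasad's proof of a theorem of Tits \cite{Pra82}.

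\subsection{Organization of paper}
Section \ref{sec:charts} collects facts on generic points of smooth formal schemes. In section \ref{sec:formal} we construct formal subgroups. In section \ref{sec:unif} we construct the torus and prove Theorem \ref{thm:A}. Sections \ref{sec:char0} and \ref{sec:comm} contain the proofs of Theorem \ref{thm:B} and Corollary \ref{cor:C}.

\subsection{Notation and conventions}
\begin{itemize}
\item We write $\cO=\cO_C$, with maximal ideal $\fm$ and residue field $k$, and $\Gamma=\log|C^\times|$. The letter $\varpi$ denotes a non-zero element of $\fm$. A bar denotes a special fiber or a specialization.
\item A rigid space is a quasi-separated adic space locally of finite type over $\Spa(C,\cO)$. Algebraic groups over $C$ are identified with their analytifications.
\item $G$ is a smooth rigid group of dimension $d$. It is separated, as its unit section is closed.
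\item For a torus $T$ with cocharacter lattice $N$, the map $\trop=-\log|\cdot|$ sends rank one points of $T$ to $N_\R$. If $\Delta\subset N_\R$ is a $\Gamma$-rational polytope or an open convex set, then $T_\Delta\subset T$ is the corresponding open subspace.
\end{itemize}

\section{Charts and their generic points}\label{sec:charts}

In this section, we set up the language used in all later proofs. We use the following standard facts freely; see \cite{BGR84,Lut16}.
\begin{enumerate}
\item[(R1)] The $C$-points are dense for the constructible topology. So a morphism lands in a quasi-compact open subset as soon as its $C$-points do. Smooth morphisms are open, and $C$-points in their image lift to $C$-points.
\item[(R2)] (Identity principle.) Two morphisms from a connected smooth space to a separated space are equal if they agree on a non-empty open subset.
\item[(R3)] A reduced affinoid $\Spa R$ has a unique affine formal model with reduced special fiber, namely $\Spf R^\circ$. Morphisms of reduced affinoids extend to these models. The supremum norm can be computed on the generic fiber of any dense open formal subscheme.
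\end{enumerate}

\begin{definition}
A \emph{chart} is the generic fiber $X$ of a given quasi-compact smooth formal $\cO$-scheme whose special fiber $\ov X$ is irreducible. A \emph{formal open} of $X$ is the generic fiber of a non-empty open formal subscheme. A morphism of charts is \emph{formal} if it extends to the models. The \emph{generic point} $\xi_X$ is the unique point of $X$ that specializes to the generic point of $\ov X$.
\end{definition}

\begin{lemma}\label{lem:chart}
Let $X$ be a chart and $f:X\to Z$ a morphism of rigid spaces.
\begin{enumerate}
\item The formal opens form a basis of neighborhoods of $\xi_X$. A quasi-compact open subset of $X$ which contains a residue class contains $\xi_X$.
\item Let $V$ be a chart which is open in $Z$ and contains $f(\xi_X)$. Then $f$ restricts to a formal morphism from a formal open of $X$ to $V$. Its reduction is dominant if and only if $f(\xi_X)=\xi_V$. If this holds and $f$ is an open immersion, then $f$ restricts to a formal isomorphism between formal opens.
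\item If $Z$ and $f$ are smooth, then $f(\xi_X)=\xi_V$ for a chart $V$ open in $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The formal opens intersect in $\{\xi_X\}$, so the first claim follows from compactness of the constructible topology. A residue class is an open unit polydisc. Its Gauss points of radius $\rho$ tend to $\xi_X$ in the Berkovich topology as $\rho\to1$, because a non-zero function on $\ov X$ has non-zero Taylor series. Quasi-compact open subsets are closed in that topology.

(2) The first two claims follow from (1) and (R3). For the last, apply the first to $f^{-1}$ as well.

(3) Put $z=f(\xi_X)$ and $e=\dim_zZ$. The residue field of the valuation $\xi_X$ has transcendence degree $\dim X$ over $k$. By Abhyankar's inequality in the fiber, it has transcendence degree at most $\dim X-e$ over that of $z$. So $z$ has an affinoid neighborhood $\Spa R$ of dimension $e$, with $e$ elements of $R^\circ$ whose residues at $z$ are algebraically independent. Then $z$ specializes to a generic point of the special fiber of $\Spf R^\circ$. This special fiber is reduced, hence generically smooth.
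\end{proof}

A product of dominant maps is dominant. So if $f(\xi_X)=\xi_V$ and $f'(\xi_{X'})=\xi_{V'}$, then $f\times f'$ sends $\xi_{X\times X'}$ to $\xi_{V\times V'}$. We use this without comment.

Let $H$ be a group with good reduction, with model $\mathcal H$. The residue class $H^+$ of $1$ is an open unit polydisc, and has no prime-to-$p$ torsion. For $\rho=|\varpi|$, the closed polydisc $H(\rho)\subset H^+$ of radius $\rho$ is the kernel of reduction modulo $\varpi$. A homomorphism between groups with good reduction is formal, by Lemma \ref{lem:chart}(2) and translation.

\begin{lemma}\label{lem:annulus}
Every morphism to $H$ from a one-dimensional open annulus, or from $\Gm$, lands in a single residue class.
\end{lemma}

\begin{proof}
The valuation at a rank one point of the annulus has residue field $k$ or $k(t)$. In the second case, every valuation of $k(t)/k$ defines a point of the annulus, hence has a center on $\ov H$. So the induced map $\operatorname{Spec}k(t)\to\ov H$ extends to $\mathbb P^1_k$. It is constant, as algebraic groups contain no complete rational curves. Thus all rank one points are sent to residue classes of closed points. These classes are open in the Berkovich topology, and the annulus is connected.
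\end{proof}

\section{Formal subgroups}\label{sec:formal}

In this section, we show that a chart mapping to a distal group generically lands in a coset of a formal subgroup. For a chart $X$ and a morphism $f:X\to G$, put
\[F_n:X^n\to G,\quad (x_1,\dots,x_n)\mapsto f(x_1)\cdots f(x_n),\qquad \xi_n=F_n(\xi_{X^n}).\]
If $f$ is smooth, then $\xi_n=\xi_{V_n}$ for a chart $V_n$ open in $G$, and multiplication sends $\xi_{V_m\times V_n}$ to $\xi_{m+n}$.

\subsection{Idempotent generic points}
The following is a variant of Weil's group chunk theorem. Compare \cite{BS95} and \cite[\S7.2]{Lut16}.

\begin{proposition}\label{prop:weil}
Let $V$ be a chart open in $G$, and $\eta=\xi_V$. Assume that multiplication sends $\xi_{V\times V}$ to $\eta$. Then $\eta$ is the generic point of a formal subgroup $H$, and $H(C)$ is the group
\[S=\{g\in G(C):g\eta=\eta=\eta g\}.\]
\end{proposition}

\begin{proof}
After shrinking $V$, the sheaf of $d$-forms on its model is generated by a left invariant form $\omega$, and also by a right invariant form. The automorphism $s(x,y)=(x,xy)$ of $G\times G$ sends $\xi_{V\times V}$ into $V\times V$, so it is formal on a formal open. It preserves $\omega\boxtimes\omega$, so its reduction is \'etale, hence dominant. The same holds for $s'(x,y)=(xy,y)$. By Lemma \ref{lem:chart}(2), there is a formal open $\Omega\subset V\times V$ on which $s$ and $s'$ are open immersions into $V\times V$ at the level of models.

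Let $V_1$ be the formal open $\pr_1(\Omega)\cap\pr_2(\Omega)$. Taking fibers of $s$ and $s'$ shows that $V_1(C)\subset S$.

Let $g\in S$ and $y\in V_1(C)$ with $gy\in V_1(C)$. As $\eta g=\eta$, we can choose $x\in V(C)$ such that both $(x,y)$ and $(xg^{-1},gy)$ lie in $\Omega$. Left translation by $x$ is a formal isomorphism from a neighborhood of $\ov y$ to a neighborhood of $\ov{xy}$. Left translation by $xg^{-1}$ is one from a neighborhood of $\ov{gy}$ to a neighborhood of $\ov{xy}$. So left translation by $g$ is a formal isomorphism from a neighborhood of $\ov y$ to a neighborhood of $\ov{gy}$. By (R1), $V_1\cap g^{-1}V_1$ is a formal open of $V_1$, and $g$ induces a formal isomorphism from it to $gV_1\cap V_1$.

Hence the models of the $gV_1$, for $g\in S$, glue to a smooth formal scheme $\mathcal H$ with irreducible special fiber. Its generic fiber is $H=\bigcup_ggV_1\subset G$, and $H(C)=S$. Left translations by $S$ extend to $\mathcal H$ and are transitive on closed points. A right translation by an element of $S$ is formal on some formal open and commutes with left translations, so it also extends. Multiplication is formal on some formal open, hence everywhere, since $(gx)(yg')=g(xy)g'$. The formula $s^{-1}(x,y)=(x,x^{-1}y)$ shows that inversion is formal on some formal open, hence again everywhere. So $\mathcal H$ is a formal group scheme. Its special fiber is a connected group, so it is quasi-compact and separated.
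\end{proof}

\subsection{Commutative groups}
The transcendence degree count in the next proof is the geometric form of the weight argument of \cite{HR19}.

\begin{proposition}\label{prop:comm}
Let $G$ be commutative, not necessarily connected. Let $X$ be a chart and $f:X\to G$ a morphism. Then $f$ maps some formal open of $X$ into a coset of a formal subgroup.
\end{proposition}

\begin{proof}
Let $V_0\subset G$ be an open subspace isomorphic to a closed polydisc. It suffices to treat the map $(x,v)\mapsto f(x)v$ on $X\times V_0$ and then to fix $v$. So we may assume that $f$ is smooth.

Put $n=d+2$. Inside $k(\ov X^n)$, let $K_i$ be the function field of the $i$-th factor and $L$ that of $\ov V_n$. The integers
\[\tau_i=\operatorname{trdeg}(LK_1\cdots K_i/K_1\cdots K_i),\qquad 0\le i\le n,\]
are non-increasing and lie in $[0,d]$. So $\tau_{i-1}=\tau_i$ for some $i$. For this $i$, adjoining $K_i$ to $LK_1\cdots K_{i-1}$ raises the transcendence degree by $\dim X$. In particular $K_i$ and $L$ are algebraically independent, so $(\pr_i,F_n)$ sends $\xi_{X^n}$ to $\xi_{X\times V_n}$.

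By commutativity, $F_n$ is the product of $f(x_i)$ and $F_{n-1}$ of the other variables. Hence the automorphism $(x,y)\mapsto(x,f(x)y)$ of $X\times G$ sends $\xi_{X\times V_{n-1}}$ to $\xi_{X\times V_n}$. By Lemma \ref{lem:chart}(2), it restricts to a formal isomorphism between formal opens. Taking fibers, we find a formal open $X_1\subset X$ with
\[f(x)\,\xi_{n-1}=\xi_n\qquad\text{for all }x\in X_1(C).\]
This relation persists if we multiply $f$ by a constant, so we may assume that $f(x_0)=1$ for some $x_0\in X_1(C)$. Then $\xi_{n-1}=\xi_n$, and therefore $\xi_{2n}=\xi_n$. Proposition \ref{prop:weil} gives a formal subgroup $H$ such that $H(C)$ is the stabilizer of $\xi_n$. It contains $f(X_1)$.
\end{proof}

\subsection{Distal groups}

\begin{lemma}\label{lem:linear}
Let $\rho:G\to\GL_e$ be a homomorphism such that the eigenvalues of every $\rho(g)$, $g\in G(C)$, have absolute value $1$. Let $X$ be an affinoid chart and $f:X\to G$ a morphism with $1\in f(X(C))$. Then $\rho(\xi_n)$ is independent of $n\ge d$.
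\end{lemma}

\begin{proof}
Let $\Sigma$ be the monoid generated by $\rho f(X(C))$. We first show that it is bounded. On an irreducible subquotient of $C^e$, the image of $G(C)$ contains a basis of the matrix algebra, by Burnside's theorem. The traces of its elements against this basis are bounded by $1$. So the image is bounded, and preserves a norm. Split a composition series of $C^e$ as a vector space. As $\rho f(X(C))$ is bounded, we can rescale the norms on the pieces so that all its elements have operator norm at most $1$. Thus $\Sigma$ is bounded. Note also that $|\det|=1$ on $\Sigma$.

Let $\phi$ be a regular function on $\GL_e$. Its absolute value at $\rho(\xi_n)$ is the supremum norm of $\phi\rho F_n$ on $X^n$. We must show that this is independent of $n\ge d$. These norms, and the bounds on $\Sigma$, are unchanged by extending $C$. So we may assume that $C$ is spherically complete with $\Gamma=\R$.

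Let $W$ be the span of the right translates of $\phi$, modulo the functions vanishing on $\Sigma$. Give it the norm $\|w\|=\sup_\Sigma|w|$. It is finite dimensional, so it has an orthonormal basis. The monoid $\Sigma$ acts by right translation on the unit ball $W^\circ$ and on $\ov W=W^\circ/\fm W^\circ$.

We claim that the supremum defining $\|w\|$ is attained. The classes of those $w\in W^\circ$ with $|w(\gamma)|<1$ for all $\gamma\in\Sigma$ form a $\Sigma$-stable subspace of $\ov W$. Choose an orthonormal basis $(w_i)$ such that $w_1,\dots,w_a$ lift a basis of this subspace, and let $W_0$ be their $\cO$-span. For $i\le a<j$, the $j$-th coordinate of $\rho f(x)\cdot w_i$ is an analytic function of $x\in X$ with values in $\fm$. By the maximum principle, all these functions are bounded by some $|\varpi|<1$. We may also assume $|w_i(1)|\le|\varpi|$ for $i\le a$. Then $W_0+\varpi W^\circ$ is $\Sigma$-stable, and evaluation at $1$ is bounded by $|\varpi|$ on it. So $\|w_i\|\le|\varpi|$ for $i\le a$. Hence $a=0$, and the claim follows.

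By (R3), the action gives a morphism $\ov X\to\operatorname{End}(\ov W)$. Let $Z_n$ be the closure of the image of $\ov X^n$ under the product map. The $Z_n$ are irreducible and increasing, and they are stationary as soon as two consecutive ones agree. The function field of $Z_n$ embeds in the residue field of the valuation $\xi_n\in G$, so $\dim Z_n\le d$. Hence $Z_n=Z_d$ for $n\ge d$.

Now let $\|w\|=1$. The residue of $w(\gamma)=(\gamma w)(1)$ is a linear function of the image of $\gamma$ in $\operatorname{End}(\ov W)$. By the claim, this function is not identically zero on $Z_d$. So $|w(\rho(\xi_n))|=1$ for all $n\ge d$.
\end{proof}

\emph{From here to the end of section \ref{sec:unif}, $G$ is connected and distal.} Let $\rho_j$ be the representation of $G$ by conjugation on $\cO_{G,1}/\fm_{G,1}^j$. Its eigenvalues are products of adjoint eigenvalues and their inverses, so Lemma \ref{lem:linear} applies to it. Let $Z=\bigcap_j\ker\rho_j$, with its reduced structure. This is a closed smooth subgroup, and $Z(C)$ is the center of $G(C)$ by (R2).

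\begin{theorem}\label{thm:generation}
Let $X$ be a chart and $f:X\to G$ a morphism. Then $f$ maps some formal open of $X$ into a coset $Hb$, where $H$ is a formal subgroup and $b\in G(C)$.
\end{theorem}

\begin{proof}
For any morphism $g:X'\to G$ from a chart, it suffices to treat $(x,x')\mapsto f(x)g(x')$ and then to fix $x'$. So we may assume that $X$ is affinoid, that $f$ is smooth, and that $1\in f(X(C))$. Replacing $f$ by $F_{d+1}$, we get $\rho_j(\xi_1)=\rho_j(\xi_2)$ for all $j$, by Lemma \ref{lem:linear}.

Let $W\subset X^3$ be the reduced closed subspace on which
\[z=f(x_3)^{-1}f(x_1)f(x_2)\]
lies in $Z$. As $\cO(X^3)$ is noetherian, $W$ is defined as a set by $\rho_j(f(x_1)f(x_2))=\rho_j(f(x_3))$ for a single $j$. So $W$ has a point lying over both $\xi_{X^2}$ and $\xi_X$. In the special fiber of the model of $W$ given by (R3), an irreducible component through its specialization dominates both $\ov X^2$ and $\ov X$. Hence there is a chart $W_1$ open in $W$ whose generic point lies over $\xi_{X^2}$ and $\xi_X$.

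Apply Proposition \ref{prop:comm} to $z:W_1\to Z$. After shrinking $W_1$, we obtain $z_0\in Z(C)$ and a formal subgroup $A$ of $Z$ such that $z_0^{-1}z$ is a formal morphism $W_1\to A$.

Let $\eta$ be the image of $\xi_{X\times A}$ under the smooth map $(x,a)\mapsto f(x)az_0^{-1}$. Write $\eta=\xi_V$, and let $\eta'$ be the image of $\xi_{V\times V}$ under multiplication. Since $A$ and $z_0$ are central, $\eta'$ is the image of $\xi_{X^2\times A}$ under $f(x_1)f(x_2)az_0^{-2}$. So it is also the image of $\xi_{W_1\times A}$ under
\[f(x_3)\,(z_0^{-1}za)\,z_0^{-1}.\]
The substitution $a\mapsto z_0^{-1}za$ is a formal automorphism of $W_1\times A$, so it fixes the generic point. Hence $\eta'=\eta$.

By Proposition \ref{prop:weil}, $\eta$ lies in a formal subgroup $H$. So $f(x)az_0^{-1}\in H$ on a formal open of $X\times A$, and it remains to fix $a$.
\end{proof}

\begin{corollary}\label{cor:filtered}
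Let $u_i:H_i\to G$, $i=1,2$, be homomorphisms from groups with good reduction. Then their images lie in a common formal subgroup. In particular, Theorem \ref{thm:A}(1) holds.
\end{corollary}

\begin{proof}
The map $u_1(x)u_2(y)$ sends a formal open $\Omega\subset H_1\times H_2$ into a coset $Hb$. For $h\in H_1(C)$, choose $(x,y)\in\Omega(C)$ with $(hx,y)\in\Omega(C)$. This gives $u_1(h)\in H$. For $h\in H_2(C)$, choose $(x,y)\in\Omega(C)$ with $(x,hy)\in\Omega(C)$. This gives $u_1(x)u_2(h)u_1(x)^{-1}\in H$, so $u_2(h)\in H$. Finally, conjugates of formal subgroups are formal subgroups, so $B$ is normal.
\end{proof}

\section{Tori and Raynaud uniformization}\label{sec:unif}

In this section, we show that $G$ is generated by its formal subgroups and a torus, and we deduce Theorem \ref{thm:A}.

\subsection{Cocharacters}

\begin{proposition}\label{prop:cochar}
\begin{enumerate}
\item Every homomorphism $\chi:\Gm\to G$ is central. If $\chi$ is non-trivial, its image lies in no formal subgroup.
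\item The group $N=\operatorname{Hom}(\Gm,G)$ is free of rank at most $d$.
\item Let $T=N\otimes\Gm$. If a formal subgroup $H$ contains the image of $T^1$, then $T^1\to H$ is a closed immersion at the level of models.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Laurent expansion shows that an analytic representation of $\Gm$ is a sum of characters $t^n$. As $G$ is distal, all $\rho_j\chi$ are trivial, so $\chi$ is central.

If $\chi(\Gm^1)\subset H^+$, then $\chi$ kills all prime-to-$p$ roots of unity. These form an infinite subset of the connected affinoid curve $\Gm^1$, so $\chi$ is trivial. With Lemma \ref{lem:annulus}, this proves the second claim. It also shows that if $\chi\ne1$ and $\chi(\Gm^1)\subset H$, then the reduction of $\chi$ is non-trivial.

(2) The group $N$ is torsion free. Let $N'\subset N$ be finitely generated and $T'=N'\otimes\Gm$. By Corollary \ref{cor:filtered}, $(T')^1$ maps to a formal subgroup $H$. By the last remark, the kernel $K$ of the reduction $\ov{T'}\to\ov H$ is finite. Thus $\rk N'\le d$.

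Take $N'$ of maximal rank. For $\chi\in N$, let $m\ge1$ be minimal with $m\chi\in N'$. Then $m\chi$ embeds $\mu_m$ in the model of $(T')^1$. The composite $\mu_m\to\mathcal H$ is trivial on the generic fiber, hence trivial. So $m$ divides the order of the group scheme $K$, and $N$ is finitely generated.

(3) Otherwise the finite kernel of $\ov T\to\ov H$ contains a subgroup $\mu_q$ with $q$ prime, embedded by some $v\in N\smallsetminus qN$. The map $v:\mu_q\to\mathcal H$ is trivial modulo $\fm$, hence modulo some $\varpi$. It is then trivial, by rigidity of groups of multiplicative type \cite[IX, \S3]{SGA3}. So $v$ factors through $[q]:\Gm\to\Gm$, a contradiction.
\end{proof}

\subsection{Morphisms from polyannuli}

\begin{proposition}\label{prop:poly}
Let $S=\Gm^r$, let $\Delta\subset\R^r$ be non-empty, open and convex, and let $f:S_\Delta\to G$ be a morphism. Assume that, for a formal subgroup $H$,
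\[c(z,t):=f(t)^{-1}f(zt)\in H\qquad\text{for all }z\in S^1(C),\ t\in S_\Delta(C).\]
Then there are a homomorphism $\chi:S\to G$ and $a\in G(C)$ with $f(t)\in a\chi(t)H$ for all $t\in S_\Delta(C)$.
\end{proposition}

\begin{proof}
We may assume $0\in\Delta$. Any two $C$-points of $S_\Delta$ are joined by a chain of one-dimensional open annuli. By Lemma \ref{lem:annulus}, the specialization of $c(z,t)$ is independent of $t$. Since
\[c(zz',t)=c(z,t)\,c(z',zt),\]
it defines a homomorphism $S^1(C)\to\ov H(k)$. By Lemma \ref{lem:chart}(2) and translation, this comes from an algebraic homomorphism $\ov S\to\ov H$. The latter lifts modulo some $\varpi$ by finite presentation, and then to a formal homomorphism $\chi:S^1\to H$ by \cite[IX, \S3]{SGA3}.

Let $\Delta'\subset\Delta$ be a $\Gamma$-rational polytope with $0$ in its interior, and $A=S_{\Delta'}$. The morphism $e(z,t)=c(z,t)\chi(z)^{-1}$ sends $S^1\times A$ into $H^+$. By the maximum principle it lands in $H(\rho)$, for some $\rho=|\varpi|<1$. It satisfies
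\[e(zz',t)=e(z,t)\cdot\chi(z)\,e(z',zt)\,\chi(z)^{-1}.\]
The morphisms $A\to H(\rho)$, modulo those landing in $H(\rho^2)$, form the module
\[\Lie\mathcal H\otimes_\cO\varpi\cO(A)^\circ/\varpi^2\cO(A)^\circ .\]
The split torus over $\cO/\varpi$ acts algebraically on it by $(z\cdot h)(t)=\Ad(\chi(z))h(zt)$, and $e$ defines a Hochschild $1$-cocycle for this action. Diagonalizable groups have no higher Hochschild cohomology \cite[I, 5.3.3]{SGA3}, so this cocycle is a coboundary.

Replacing $f$ by $fh$, where $h:A\to H(\rho)$, replaces $e$ by $h(t)^{-1}e(z,t)\chi(z)h(zt)\chi(z)^{-1}$. So a suitable $h$ moves $e$ into $H(\rho^2)$. Iterating and passing to the limit, we obtain $h:A\to H(\rho)$ such that $f'=fh$ satisfies $f'(zt)=f'(t)\chi(z)$. In particular, $\psi=f'(1)^{-1}f':A\to G$ extends $\chi$.

Let $m$ be prime to $p$. The morphism $t\mapsto\psi(t)^m$ is invariant under $\mu_m^r$ on $S^1$, hence on $A$ by (R2). It descends along $[m]:A\to S_{m\Delta'}$ to a morphism $S_{m\Delta'}\to G$ extending $\chi$. By (R2), these morphisms glue to a homomorphism $\chi:S\to G$, which extends $\psi$ and is independent of $\Delta'$. As $\chi$ is central, we get $f(t)=f(1)h(1)\chi(t)h(t)^{-1}\in f(1)\chi(t)H$.
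\end{proof}

\subsection{Morphisms from semi-stable spaces}
A formal $\cO$-scheme is \emph{strictly semi-stable} if, Zariski locally, it is \'etale over
\[\mathcal S_r=\Spf\cO\langle t_0,\dots,t_r,t_{r+1}^{\pm1},\dots,t_n^{\pm1}\rangle/(t_0\cdots t_r-\pi)\]
for some $0\le r\le n$ and $0\ne\pi\in\fm$. We use the following result.

\begin{theorem}[Temkin {\cite[Corollary 3.3.2]{Tem17}}]\label{thm:temkin}
Every smooth quasi-compact rigid space over $C$ has an \'etale covering by an affinoid with a strictly semi-stable formal model.
\end{theorem}

\begin{proposition}\label{prop:semistable}
Let $X$ be the generic fiber of a quasi-compact strictly semi-stable formal scheme $\mathcal X$, and $f:X\to G$ a morphism. There are a formal subgroup $H$ and a polytope $\Delta\subset N_\R$ such that $f(X(C))$ lies in finitely many left translates of the image of $H\times T_\Delta$.
\end{proposition}

\begin{proof}
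By Corollary \ref{cor:filtered}, the statement is local on $\mathcal X$. So we may assume that $\mathcal X$ is affine and \'etale over $\mathcal S_r$, and that the smooth stratum $\ov Z=\{t_0=\dots=t_r=0\}\subset\ov X$ is irreducible or empty. For $r\ge1$ and $i\le r$, the open subset $\{t_i\neq0\}$ of $\mathcal X$ is \'etale over $\mathcal S_{r-1}$. By induction on $r$, it suffices to treat the points which specialize to $\ov Z$.

\emph{Step 1: the maximum principle.} Let $D$ be the open unit disc. For $w\in D^n$, multiply $t_i$ by $1+w_i$ for $1\le i\le n$, and divide $t_0$ by $\prod_{i=1}^r(1+w_i)$. On $\{|w|\le|\varpi|\}$ this is a family of automorphisms of $\mathcal S_r$ congruent to the identity modulo $\varpi$. By \'etaleness, it lifts uniquely to a family of maps $\mathcal X\to\mathcal X$ with the same property. We obtain a morphism $\alpha:X\times D^n\to X$ with $\alpha(x,0)=x$. We claim that there is a formal subgroup $H$ such that
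\[F(x,w):=f(x)^{-1}f(\alpha(x,w))\in H\qquad\text{on all of }X\times D^n.\]

The special fiber $\ov X$ is reduced. Apply Theorem \ref{thm:generation} to a chart in each of its irreducible components, and note that $Hb=b(b^{-1}Hb)$. By Corollary \ref{cor:filtered} and Lemma \ref{lem:chart}(2), we find one formal subgroup $H$ and a dense open formal subscheme of $\mathcal X$, with generic fiber $U$, such that on each component of $U$ the map $f$ is a left translate of a formal morphism to $H$.

Then $F$ maps $U\times\{|w|\le\rho\}$ into $H(\rho)$ for all $\rho<1$ in $|C^\times|$. In the coordinates of the polydisc $H^+$, the restriction of $F$ to $U\times D^n$ is therefore a series
\[\sum_{j\ne0}c_jw^j,\qquad c_j\in\cO(U)^d,\quad |c_j|\le1 .\]
Since $X$ is quasi-compact and $F(x,0)=1$, the map $F$ sends $X\times\{|w|\le\epsilon\}$ into $H^+$ for small $\epsilon$. So each $c_j$ extends to $X$, and $|c_j|\le1$ on $X$ by (R3). The series thus defines a morphism $X\times D^n\to H^+$. It equals $F$ by (R2), which proves the claim.

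\emph{Step 2: the fibers of tropicalization.} Let $\Delta_0=\{s\in\R^r:s_i>0,\ \sum s_i<-\log|\pi|\}$. For $s\in\Delta_0\cap\Gamma^r$, let $X_s\subset X$ be defined by $-\log|t_i|=s_i$ for $1\le i\le r$. The $C$-points which specialize to $\ov Z$ are exactly those of the $X_s$.

Rescaling $t_1,\dots,t_r$ gives a map from an $n$-dimensional formal torus to $\mathcal S_r$. The pullback of $\mathcal X$ is a smooth model of $X_s$ with special fiber $\ov Z\times\Gm^r$. So $X_s$ is a chart. An \'etale map induces isomorphisms on residue classes \cite[Lemma 4.4]{Ber99}, so the residue classes of $X_s$ are the sets $\alpha(x,D^n)$.

By Step 1, each residue class of $X_s$ is mapped into a left coset of $H$. By Lemma \ref{lem:chart}(1), each of these cosets contains $f(\xi_{X_s})$. Hence $f(X_s)$ lies in a single left coset of $H$.

\emph{Step 3: conclusion.} Put $S=\Gm^r$. The residue class in $X$ of a closed point of $\ov Z$ is isomorphic to $S_{\Delta_0}\times D^{n-r}$, with $t_1,\dots,t_r$ as coordinates on the first factor. We get a morphism $\iota:S_{\Delta_0}\to X$ which maps the fiber over $s$ into $X_s$. By Step 2, Proposition \ref{prop:poly} applies to $f\iota$. Using Step 2 again, we find
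\[f(x)\in a\,\chi(t_1(x),\dots,t_r(x))\,H\]
for every $x\in X(C)$ which specializes to $\ov Z$. Finally, $\chi$ factors through $T$ by the definition of $N$, and $\Delta_0$ is bounded.
\end{proof}

\subsection{The uniformization theorem}

\begin{theorem}\label{thm:unif}
Parts (3) and (4) of Theorem \ref{thm:A} hold.
\end{theorem}

\begin{proof}
We consider only formal subgroups $H$ containing $T^1$. They are cofinal by Corollary \ref{cor:filtered}.

\emph{Step 1: the group $E$.} By Proposition \ref{prop:cochar}, the model of $T^1$ is a closed central subtorus of $\mathcal H$. The quotient exists modulo every $\varpi$, by \cite[VI$_{\mathrm A}$, \S3]{SGA3}, as $\cO/\varpi$ is a filtered colimit of artinian local rings. So $H/T^1$ has good reduction. The torsor $H\to H/T^1$ is trivial locally on the model, since the torus is split. Hence $E_H=(H\times T)/T^1$ is a rigid group, an extension of $H/T^1$ by $T$, and it contains $H$ as an open subgroup.

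Tropicalization extends to $E_H$, with kernel $H$. For a $\Gamma$-rational polytope $\Delta$, let $E_{H,\Delta}$ be the image of $H\times T_\Delta$. It is a quasi-compact open subset. If $H\subset H'$, then $H/T^1\to H'/T^1$ and $E_H\to E_{H'}$ are open immersions. The unions are $B/T^1$ and $E$.

\emph{Step 2: the kernel.} The homomorphism $E_H\to G$ is the identity on $H$, so it is \'etale. Let $Y_H$ be its kernel, a constant group, and $G_H$ its open image. If $\Lambda\subset T$ is the preimage of $H$, then $Y_H\cong\Lambda/T^1$. So $Y_H$ is central, and $\trop$ identifies it with a subgroup of $N\otimes\Gamma$. We show that this subgroup is discrete in $N_\R$.

Let $\Delta$ be a $\Gamma$-rational cube around $0$. Then $\Lambda\cap T_\Delta$ is a finite union of rational subsets of $T_\Delta$. A point $y\in\Delta\cap(N\otimes\Gamma)$ lies in $Y_H$ if and only if the Gauss point over $y$ lies in $\Lambda$. For $0\ne g\in\cO(T_\Delta)$, the value of $-\log|g|$ at this Gauss point is a minimum of finitely many affine functions of $y$, with integral slopes and constants in $\Gamma$. So $Y_H\cap\Delta$ is the set of $\Gamma$-points of a finite union of $\Gamma$-rational polytopes.

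If one of these polytopes had an edge, let $0\ne v\in N$ be its direction. The group $Y_H$ would contain $v\otimes\Gamma$, so $v$ would map $\Gm$ into $H$. This contradicts Proposition \ref{prop:cochar}(1). Hence $Y_H$ is discrete, and the assertions on $Y=\bigcup_HY_H$ follow.

If $\Delta$ is a small cube, then $E_{H,\Delta}\to G$ is an \'etale monomorphism, hence an open immersion. The preimage in $E$ of its image is the disjoint union of the $Y$-translates of $E_{H,\Delta}$. The translates of $E_{H,\Delta}$ by $C$-points cover $E_H$. So $E\to\bigcup_HG_H$ is a covering for the analytic topology.

\emph{Step 3: surjectivity.} Let $U\subset G$ be a connected quasi-compact open subset containing $1$. Apply Proposition \ref{prop:semistable} to a covering of $U$ given by Theorem \ref{thm:temkin}. By (R1), $U$ lies in finitely many translates of the image of some $E_{H,\Delta}$. So it lies in a union of cosets $aG_H$ with $a\in G(C)$. Distinct cosets are disjoint and open, so $U\subset G_H$.

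As $G$ is connected, every quasi-compact open subset lies in such a $U$. Thus $G=\bigcup_HG_H$. A homomorphism of connected distal groups respects $B$, by Corollary \ref{cor:filtered}, and it respects $N$. This gives functoriality and proves (3).

\emph{Step 4: proof of (4).} Suppose that $G$ is generated by a quasi-compact open subset. By Step 3, $G=G_H$ for some $H$. Tropicalization descends to a map from the rank one points of $G$ to $N_\R/Y_H$, compatible with translations. Let $H'$ be any formal subgroup. Each $h\in H'(C)$ fixes $\xi_{H'}$, so it maps to $0$ in $N_\R/Y_H$. Hence $h\in H(C)$. So $B=H$ and $Y=Y_H$.

Conversely, if $B$ has good reduction, then $G=G_B$ is generated by the image of $E_{B,\Delta}$, for any cube $\Delta$ around $0$. It is quasi-compact if and only if it equals this image for large $\Delta$. This holds if and only if $N_\R/Y$ is compact.
\end{proof}

\section{Rigid analytic groups in characteristic zero}\label{sec:char0}

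In this section, we assume $\operatorname{char}C=0$ and prove Theorem \ref{thm:B}. Let $G$ be connected, with Lie algebra $\fg$. Let $J\subset\operatorname{Aut}(\fg)$ be the smallest algebraic subgroup whose Lie algebra contains $\ad\fg$. It is connected and acts trivially on the center of $\fg$. By (R2), it is the Zariski closure of $\Ad G(C)$.

\subsection{Contraction subgroups}
Fix $g\in G(C)$. Write $\fg=\fg_+\oplus\fg_0\oplus\fg_-$, where the summands collect the generalized eigenspaces of $\Ad(g)$ with eigenvalues of absolute value $<1$, $=1$ and $>1$ respectively. Choose a cocharacter $\nu$ of $J$ which commutes with $\Ad(g)$ and has positive, zero and negative weights on these summands.

Such a $\nu$ exists. Indeed, a power of the semisimple part of $\Ad(g)$ generates a Zariski dense subgroup of a torus of $J$. Its tropicalization is a real cocharacter with the required signs, and we can choose an integral one with the same signs.

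Let $J^\nu$ be the centralizer of $\nu$, and $M=\Ad^{-1}(J^\nu)$. This closed subgroup contains $g$. Its Lie algebra is $\fg_0$, because the center of $\fg$ has weight zero. Let $\fn$ be the subalgebra generated by $\fg_+$ and $\fg_-$. It is normalized by $\fg_0$, so it is an ideal.

The radical of $\fn$ is nilpotent. Indeed, the derivation $d\nu$ maps the radical into the nilradical $\mathfrak u$. So it acts trivially on the center of the reductive algebra $\fn/\mathfrak u$, hence on its abelianization. This abelianization is spanned by vectors of non-zero weight, so it vanishes.

Thus $\fn=\Lie P$ for an algebraic group $P=U\rtimes S$, with $U$ unipotent and $S$ semisimple and simply connected. We have $\operatorname{Aut}(P)=\operatorname{Aut}(\fn)$, so $G$ and $\nu$ act on $P$. Let $U^\pm\subset P$ be the unipotent subgroups with Lie algebras $\fg_\pm$, and let $P_0$ be the fixed subgroup of $\nu$. Then $P_0$ is connected and normalizes $U^\pm$, and $U^-P_0U^+$ is open in $P$ \cite[Proposition 2.1.8]{CGP15}.

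\begin{lemma}\label{lem:integrate}
The inclusion $\fn\subset\fg$ integrates to a homomorphism $\varphi:P\to G$ with finite kernel. Moreover $\Ad\circ\varphi$ is algebraic.
\end{lemma}

\begin{proof}
The exponential $\exp_G$ is defined near $0\in\fg$, and $\Ad(g)$ contracts $\fg_+$. So the formula
\[\varphi(\exp X)=g^{-n}\exp_G(\Ad(g)^nX)\,g^n,\qquad n\gg0,\]
defines a morphism $U^+\to G$. It is a homomorphism near $1$, hence everywhere by (R2), and $\Ad\varphi(\exp X)=\exp(\ad X)$. Using $g^{-1}$, we define $\varphi$ on $U^-$ in the same way.

Let $F$ be the function field of $P$, and let $Q\subset P(F)$ be the subgroup generated by $U^\pm(F)$. We claim that $Q=P(F)$. The $F$-points of $U^-P_0U^+$ generate $P(F)$, so $Q$ is normal. The cocharacter $\nu$ acts non-trivially on every simple factor $S_i$ of $S$. Every proper normal subgroup of $S_i(F)$ is central, and $S_i(F)$ is perfect, because $S_i$ is split and simply connected \cite{Tit64}. So $Q$ surjects onto $S(F)$, and $P(F)/Q$ is nilpotent. The abelianization of $P(F)$ is $(\fn/[\fn,\fn])\otimes F$, and it is generated by $U^\pm(F)$. The claim follows.

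Apply the claim to the generic point of $P$. We obtain a dense Zariski open subset $\Omega\subset P$ and algebraic maps $u_i$ from $\Omega$ to $U^+$ or $U^-$, with $u_1(y)\cdots u_l(y)=y$. Put $\varphi_1=\varphi(u_1)\cdots\varphi(u_l):\Omega\to G$. By the product rule, $\varphi_1$ pulls back the left Maurer--Cartan form of $G$ to that of $P$.

For $x\in P(C)$, the map $y\mapsto\varphi_1(xy)\varphi_1(y)^{-1}$ on $\Omega\cap x^{-1}\Omega$ therefore has zero differential. It is constant by (R2). Call its value $\varphi(x)$. This formula shows that $\varphi$ is an analytic homomorphism, that its differential is the inclusion, and that $\Ad\circ\varphi$ is algebraic.

The kernel is a closed discrete normal subgroup, so it is central. The center of $P$ is the product of a finite group and a vector group. A vector group has no non-zero closed discrete subgroup, since $\Z$ is bounded in $C$. So the kernel is finite.
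\end{proof}

By (R2), $\varphi$ is equivariant for the action of $G$ on $P$ and conjugation on $G$. In particular its image is normal.

\begin{proposition}\label{prop:levi}
We have $\varphi^{-1}(M)=P_0$. The map $P\rtimes M\to G$ is smooth and surjective, and $M$ is connected.
\end{proposition}

\begin{proof}
Clearly $\varphi(P_0)\subset M$. If $\varphi(x)\in M$, then $t\mapsto\nu(t)(x)\,x^{-1}$ maps $\Gm$ to the identity component of $\ker(\Ad\circ\varphi)$. That component is a central unipotent group fixed by $\nu$. So the map is a homomorphism, hence trivial, and $x\in P_0$.

Let $\mathfrak j=\Lie J$. Its vectors of non-zero weight for $\nu$ lie in $[\mathfrak j,\mathfrak j]$, which equals $[\ad\fg,\ad\fg]$ by \cite[Corollary 7.9]{Bor91}. So they lie in $\ad\fg_\pm$. Thus the normal algebraic subgroup $\Ad\varphi(P)$ and $J^\nu$ generate the connected group $J$, and $P\times J^\nu\to J$ is smooth and surjective. Its pullback along $\Ad:G\to J$ is the map $P\times M\to G$.

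Finally, $\varphi(P_0)$ lies in the identity component of $M$. So the images of $P\times M'$, where $M'$ runs over the connected components of $M$, are disjoint open subsets covering $G$. Hence there is only one component.
\end{proof}

\subsection{The structure theorem}

\begin{lemma}\label{lem:hyperbolic}
If $G$ is not distal, then there is a homomorphism $\chi:\Gm\to G$ with $\Ad\circ\chi$ non-trivial.
\end{lemma}

\begin{proof}
We first prove the following by induction on the dimension: if $\delta:G'\to\Gm$ is a character of a connected group and $|\delta|$ is non-constant, then $\delta\chi\neq1$ for some $\chi:\Gm\to G'$. If $G'$ is distal, this follows from Theorem \ref{thm:A}, since $|\delta|=1$ on formal subgroups. Otherwise, Proposition \ref{prop:levi} gives $G'=\varphi(P)M$ with $M$ connected of smaller dimension. The character $\delta\varphi$ is trivial on the affine spaces $U^\pm$, hence on $P$. So we may replace $G'$ by $M$.

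Now choose $g\in G(C)$ with $\fg_+\ne0$. Apply the above to the corresponding group $M$, which contains $g$, and to the determinant of its action on $\fg_+$.
\end{proof}

\begin{theorem}\label{thm:general}
Theorem \ref{thm:B} holds.
\end{theorem}

\begin{proof}
Choose $\chi:\Gm\to G$ whose fixed space in $\fg$ has minimal dimension. Apply Proposition \ref{prop:levi} to $g=\chi(\varpi)$ and $\nu=\Ad\circ\chi$. It gives $G\cong(P\rtimes M)/P_0$, where $P_0$ is embedded by $x\mapsto(x,\varphi(x)^{-1})$.

As $\chi$ acts trivially on $\Lie M=\fg_0$, it centralizes $M$. If $M$ were not distal, Lemma \ref{lem:hyperbolic} would give $\chi':\Gm\to M$ acting non-trivially on $\fg_0$. For large $n$, the homomorphism $\chi^n\chi'$ would have a smaller fixed space than $\chi$. So $M$ is distal.

For (1), let $B$ and $T$ be attached to $M$ by Theorem \ref{thm:A}, and take $L=P\rtimes T$. The action of $T$ on $P$ is algebraic, because analytic representations of tori are algebraic.

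For (2), suppose that $G$ has no non-trivial homomorphism from $\Gm$. It is distal by Lemma \ref{lem:hyperbolic}, and $G=B$ by Theorem \ref{thm:A}. Conversely, let $G$ be a filtered union of formal subgroups. Then $G$ is distal. A homomorphism $\Gm\to G$ maps a closed annulus generating $\Gm$ into some formal subgroup, so it is trivial by Proposition \ref{prop:cochar}(1).
\end{proof}

\section{Commutative rigid analytic groups}\label{sec:comm}

In this section, $G$ is connected, smooth and commutative, and is written additively. We keep the notation of the proof of Theorem \ref{thm:unif}.

\begin{proof}[Proof of Corollary \ref{cor:C}]
(1) Let $t$ and $a$ be the toric and abelian ranks of $\ov H$. For $m$ prime to $p$, the map $[m]$ is finite \'etale and surjective on $\mathcal H$, with kernel $(\Z/m)^{t+2a}$. The integers $t+2a$ and $\rk Y_H$ are bounded and non-decreasing in $H$. So they are constant for $H$ containing some $H_0$.

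For such $H$, the group $H(C)/H_0(C)$ has no prime-to-$p$ torsion, since $H_0$ is $m$-divisible and contains $H[m]$. It contains the finite group $Y_H/Y_{H_0}$, which is therefore a $p$-group. Thus $Y[1/p]=Y_{H_0}[1/p]$.

The map $[m]$ is \'etale and surjective on $E$, with kernel $B[m]=H_0[m]$. So it is \'etale and surjective on $G$, and $G[m]$ is an extension of $Y/mY$ by $H_0[m]$. This gives the claim with $h=t+2a+\rk Y$. We have $h\le2d$ because $\rk Y\le\rk N\le t$.

(2) A semi-abeloid variety is a torsor under a torus over a proper space, so it is partially proper. It is generated by a closed polyannulus together with a quasi-compact open subset which surjects onto its abeloid quotient.

Conversely, assume these two properties. By Theorem \ref{thm:A}(4), $B$ has good reduction. Let $L$ be the completed residue field at $\xi_B$. A valuation ring of $k(\ov B)$ containing $k$ defines a valuation ring $L^+\subset L^\circ$. By partial properness, $\xi_B$ extends to a map $\Spa(L,L^+)\to G$. This lifts to the covering $E$, as the source has a unique closed point. Projecting to $B/T^1$, we see that the valuation has a center on $\ov B/\ov T$. So $\ov B/\ov T$ is proper, and the model of $B/T^1$ is a formal abelian scheme.

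Choose a subtorus $T'\subset T$ whose real cocharacter space is complementary to $Y\otimes\R$. Then $Y$ is a lattice of full rank in $E/T'$, so $(E/T')/Y$ is an abeloid variety \cite[\S1]{BL91}. The group $G$ is an extension of it by $T'$.

(3) Fargues requires $[p]$ to be finite, surjective and topologically nilpotent. The last condition excludes prime-to-$p$ torsion. Conversely, if $h=0$, then $G=B$ and every $\ov H$ is unipotent. So a power of $[p]$ maps $H$ into some $H(\rho)$, and $[p]$ is topologically nilpotent on $H(\rho)$.

(4) We have $G(C)/B(C)=(N\otimes\Gamma)/Y$. So the kernel of the last map consists of those $g$ which have a non-zero multiple in $B(C)$. It contains both summands. Conversely, let $g$ be in the kernel. As $k=\ov{\mathbb F}_p$, every $\ov H(k)$ is a torsion group. So $mg\in G\langle p^\infty\rangle(C)$ for some $m$ prime to $p$. The group $G\langle p^\infty\rangle(C)$ is an extension of a $p$-power torsion group by $H^+(C)$, so it is uniquely $m$-divisible. Hence $g$ lies in the sum, and the sum is direct.
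\end{proof}

\begin{example}\label{ex}
Inverting $p$ in Corollary \ref{cor:C}(1) is necessary. Let $C=\mathbb C_p$, and choose a homomorphism $\Z[1/p]\to C^\times$, $a\mapsto q^a$, with $|q|<1$. The subgroup $\{(q^a,a):a\in\Z[1/p]\}$ of $\Gm\times\Ga$ is discrete, since its elements with $|a|\le|p|^{-j}$ are those with $a\in p^{-j}\Z$. The quotient $G$ is the increasing union of the quasi-compact groups
\[G_j=\bigl(\Gm\times\{|x|\le|p|^{-j}\}\bigr)/p^{-j}\Z .\]
As in Step 4 of the proof of Theorem \ref{thm:unif}, the largest formal subgroup of $G_j$ is $\Gm^1\times\{|x|\le|p|^{-j}\}$. Hence $B=\Gm^1\times\Ga$, $T=\Gm$, $E=\Gm\times\Ga$ and $Y\cong\Z[1/p]$.
\end{example}

\begin{thebibliography}{NSZ26}
\bibitem[Ber90]{Ber90} V. Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Math. Surveys Monogr. 33, AMS, 1990.
\bibitem[Ber99]{Ber99} V. Berkovich, Smooth $p$-adic analytic spaces are locally contractible, \emph{Invent. Math.} 137 (1999), 1--84.
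\bibitem[Bor91]{Bor91} A. Borel, \emph{Linear algebraic groups}, 2nd ed., Springer, 1991.
\bibitem[Bos70]{Bos70} S. Bosch, $k$-affinoide Gruppen, \emph{Invent. Math.} 10 (1970), 128--176.
\bibitem[Bos76]{Bos76} S. Bosch, Rigid analytische Gruppen mit guter Reduktion, \emph{Math. Ann.} 223 (1976), 193--205.
\bibitem[BGR84]{BGR84} S. Bosch, U. G\"untzer and R. Remmert, \emph{Non-Archimedean analysis}, Springer, 1984.
\bibitem[BL91]{BL91} S. Bosch and W. L\"utkebohmert, Degenerating abelian varieties, \emph{Topology} 30 (1991), 653--698.
\bibitem[BS95]{BS95} S. Bosch and K. Schl\"oter, N\'eron models in the setting of formal and rigid geometry, \emph{Math. Ann.} 301 (1995), 339--362.
\bibitem[CGP15]{CGP15} B. Conrad, O. Gabber and G. Prasad, \emph{Pseudo-reductive groups}, 2nd ed., Cambridge Univ. Press, 2015.
\bibitem[Far19]{Far19} L. Fargues, Groupes analytiques rigides $p$-divisibles, \emph{Math. Ann.} 374 (2019), 723--791.
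\bibitem[Ger26]{Ger26} L. Gerth, A Dieudonn\'e theory for analytic $p$-divisible groups and applications to Shimura varieties, arXiv:2602.05764.
\bibitem[HR19]{HR19} E. Hrushovski and S. Rideau-Kikuchi, Valued fields, metastable groups, \emph{Selecta Math.} 25 (2019); corrected version, arXiv:1709.08801.
\bibitem[KW26]{KW26} S. Kaib and A. Werner, Abeloid varieties over higher rank valued fields: Raynaud uniformization and N\'eron models, arXiv:2610.01354.
\bibitem[L\"ut95]{Lut95} W. L\"utkebohmert, The structure of proper rigid groups, \emph{J. reine angew. Math.} 468 (1995), 167--219.
\bibitem[L\"ut16]{Lut16} W. L\"utkebohmert, \emph{Rigid geometry of curves and their Jacobians}, Springer, 2016.
\bibitem[Mac24]{Mac24} M. Maculan, The universal vector extension of an abeloid variety, \emph{\'Epijournal G\'eom. Alg\'ebrique} 8 (2024), Article 4.
\bibitem[NSZ26]{NSZ26} K.-H. Nguyen-Dang, X. Shen and H. Zhao, Rigid analytic 1-motives and conjugate uniformization of abeloid varieties, arXiv:2608.25424.
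\bibitem[Pra82]{Pra82} G. Prasad, Elementary proof of a theorem of Bruhat--Tits--Rousseau and of a theorem of Tits, \emph{Bull. Soc. Math. France} 110 (1982), 197--202.
\bibitem[Ray71]{Ray71} M. Raynaud, Vari\'et\'es ab\'eliennes et g\'eom\'etrie rigide, \emph{Actes du Congr\`es International des Math\'ematiciens (Nice, 1970)}, vol. 1, 473--477.
\bibitem[SGA3]{SGA3} M. Demazure and A. Grothendieck, \emph{Sch\'emas en groupes}, Lecture Notes in Math. 151--153, Springer, 1970.
\bibitem[Tem17]{Tem17} M. Temkin, Altered local uniformization of Berkovich spaces, \emph{Israel J. Math.} 221 (2017), 585--603; arXiv:1503.05729.
\bibitem[Tit64]{Tit64} J. Tits, Algebraic and abstract simple groups, \emph{Ann. of Math.} 80 (1964), 313--329.
\end{thebibliography}

\end{document}
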